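\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\diag}{\mathrm{diag}}
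\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\epsilon}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

\title{Potential automorphy for regular polarizable Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\subjclass[2020]{11R39 (primary), 11F80 (secondary)}
\keywords{Galois representation, potential automorphy, Fontaine--Mazur conjecture, Dwork family}

\begin{abstract}
Let $r$ be a geometric $p$-adic Galois representation of a CM or totally real field which has distinct Hodge--Tate numbers, is polarizable with sign $+1$, and is irreducible over the $p$-cyclotomic tower. We prove that $r$ is potentially automorphic. The prime and the dimension are arbitrary, nothing is assumed about the residual representation, and nothing more is assumed at the places above $p$. The method is to join a tensor multiple of $r$ to an automorphic representation by a one-parameter family of approximate Galois representations, and to continue a Hecke eigenvector analytically along this family.
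\end{abstract}
\maketitle

\section{Introduction}

\subsection{} Fontaine, Mazur and Langlands predict that irreducible geometric Galois representations are automorphic. We prove a potential form of this prediction in the regular polarizable case. One definition is needed before the statement.

Throughout, $p$ is a prime and $\eps$ is the $p$-adic cyclotomic character. The field $F$ is imaginary CM or totally real, $F^+$ is its maximal totally real subfield, $c\in G_{F^+}$ is a complex conjugation, and $F_\infty=F(\zeta_{p^\infty})$.

\begin{definition}
A continuous representation $r:G_F\to\GL_n(\Qbar_p)$ is \emph{polarizable} if there are a character $\mu$ of $G_{F^+}$ (the \emph{multiplier}), taking the same value on all complex conjugations, and a nondegenerate pairing with $\langle r(\sigma)x,r(c\sigma c)y\rangle=\mu(\sigma)\langle x,y\rangle$ for $\sigma\in G_F$. It has \emph{sign $+1$} if the pairing can be taken symmetric. It is \emph{automorphic} if it is attached to a regular algebraic, polarizable, cuspidal automorphic representation of $\GL_n(\mathbb A_F)$.
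\end{definition}

\begin{theorem}\label{main}
Let $p$ be any prime and let $r:G_F\to\GL_n(\Qbar_p)$ be continuous and irreducible. Suppose that:
\begin{enumerate}
\item $r$ is unramified outside a finite set of places.
\item $r$ is de Rham above $p$, with $n$ distinct Hodge--Tate numbers at each embedding $F\to\Qbar_p$.
\item $r$ is polarizable with sign $+1$, with multiplier $\mu$ say.
\item $r|_{G_{F_\infty}}$ is irreducible; or, more generally, each of its irreducible constituents $V$ satisfies $V^c\cong V^\vee\otimes\mu$.
\end{enumerate}
Then there is a finite extension $F'/F$, of the same kind as $F$ (CM or totally real), such that $r|_{G_{F'}}$ is automorphic.

One can take $F'$ linearly disjoint from any given finite extension of $F$. If $F$ is Galois over a given subfield $F_0$ of the same kind, one can also take $F'$ Galois over $F_0$.
\end{theorem}

\begin{corollary}\label{cor}
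Such an $r$ belongs to a strictly pure compatible system over $F$. In particular its Weil--Deligne representations are pure at all finite places, and its $L$-function has a meromorphic continuation and the expected functional equation.
\end{corollary}

\begin{corollary}\label{odd}
If $n$ is odd, every irreducible polarizable $r$ satisfying (1) and (2) is potentially automorphic. If $p$ is odd and $\zeta_p\in F$, then (4) can be omitted for every $n$.
\end{corollary}

Barnet-Lamb \cite{bl}, extending \cite{hsbt}, proved potential automorphy for crystalline $r:G_F\to\GL_n(\Z_p)$ of even dimension with Hodge--Tate numbers $0,\dots,n-1$. He assumed that $p$ is large and splits in an auxiliary field, that there is a Steinberg place, and that $\bar r$ satisfies several conditions. The standard general result is now that of Barnet-Lamb, Gee, Geraghty and Taylor \cite[Theorem 4.5.1]{blggt}. It gives our conclusion under (1)--(3) when $p\ge2(n+1)$, $\zeta_p\notin F$, $\bar r|_{G_{F(\zeta_p)}}$ is irreducible, and $r$ is potentially diagonalizable above $p$. Theorem \ref{main} goes further in two ways.
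\begin{itemize}
\item Any de Rham behaviour above $p$ is allowed, including nonzero monodromy. For comparison, Bartlett, Le Hung and Levin \cite{blhl} recently proved potential diagonalizability for potentially crystalline representations with $n=3$ and Hodge--Tate numbers $0,1,2$.
\item There is no condition on $\bar r$ or on $p$. For instance, $p$ may be $2$ and $\bar r$ trivial. Thorne \cite{th2} obtained this for $n=2$, $F$ totally real, and $r$ potentially crystalline and ordinary with Hodge--Tate numbers $0,1$. See also \cite{dt}, and the introduction of \cite{th2} for the much stronger results known for $\GL_2$ over $\Q$.
\end{itemize}

The sign condition is necessary for the conclusion \cite{bc}. We expect (4) to follow from the other hypotheses for all $n$ and $F$, but we do not prove this. Unlike \cite{bl}, we do not control the ramification of $F'/F$. We also say nothing about non-polarizable representations, for which see \cite{qian}.

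\subsection{The strategy} The argument has four stages.
\begin{enumerate}
\item Take two de Rham representations of a $p$-adic field with the same Hodge--Tate numbers and conjugate monodromy operators. After tensoring with a sum of two characters and enlarging the field, we put them in one irreducible semistable family (\S\ref{sec:local}). We first build a family of Kisin modules. We then make it semistable using Colmez's theorem that $\Qbar_p$ is dense in $B_\dR^+$; a linear use of this density appears in \cite{iz}.
\item We show that potential automorphy passes between two congruent global representations which are joined in this way at each place (\S\ref{sec:transfer}). Moret-Bailly's theorem gives a global family modulo a fixed power of $p$, and Taylor--Wiles primes let us lift it modulo any higher power. The idea that a deep enough congruence can replace residual hypotheses is Thorne's \cite{th2}. Our treatment of bounded torsion is indebted to \cite{pan,nt,th1,fkp}.
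\item We construct two automorphic representations (\S\ref{sec:aux}). The first, $r'$, has the same local invariants as $r$. The second, $s$, comes from the Dwork family, and its reduction is built from regular representations of a finite group. This makes $r\otimes s$ and $r'\otimes s$ congruent.
\item We apply stage (2) to these tensor products, and then cancel $s$ at a second prime (\S\ref{sec:final}). The use of tensor products goes back to Harris \cite{har} and \cite{blggt}, and cancellation in a compatible system to \cite{ceg}.
\end{enumerate}
This treats the case where $F$ is CM and $r|_{G_{F_\infty}}$ is irreducible. The remaining cases and the corollaries are deduced in \S\ref{sec:ind}.

\subsection{Conventions and quoted results}\label{sec:quoted}
Until \S\ref{sec:ind}, $F$ is CM. We write $E$ for a finite extension of $\Q_p$, enlarged when convenient, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. The Hodge--Tate number of $\eps$ is $-1$. We normalize multipliers to be $-1$ on complex conjugations. A representation of sign $+1$ then extends to a homomorphism from $G_{F^+}$ to the group $\cG_n=(\GL_n\times\GL_1)\rtimes\{1,\jmath\}$ of \cite[\S2.1]{cht}. After a twist, a geometric such representation has multiplier $\eps^{1-n}$ on $G_F$ \cite[Lemma A.2.5]{blggt}. The \emph{Jordan type} of a local representation is that of the monodromy operator on its Weil--Deligne representation.

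To \emph{extend $F$} is to replace it by a CM extension, Galois over $F_0$, which can be chosen linearly disjoint from any given finite extension. A compact $p$-adic Lie group has open Frattini subgroup. So we can, and always do, keep unchanged the joint image of $G_{F^+}$ under $\eps$ and the representations already introduced. A soluble such extension can make the completions at finitely many finite places as large as we like. In particular it can put $F$ in \emph{standard position}: $F/F^+$ is unramified at finite places, $[F^+:\Q]$ is even, and the finitely many finite places under discussion split in $F/F^+$.

We use the following results.

\smallskip\noindent\textbf{(A)} An automorphic representation lies in a pure compatible system of sign $+1$, with local-global compatibility at all finite places (\cite[Theorem 2.1.1]{blggt}, \cite{car}). Conversely, an irreducible member of a pure, regular, polarizable weakly compatible system of sign $+1$ is automorphic after extending $F$ \cite[Theorem 2.1]{pt}. So automorphy of an irreducible representation can be restored after any of our extensions by a further one.

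\smallskip\noindent\textbf{(B)} A smooth geometrically connected variety over $F^+$ which has points at all real places acquires an $F^+$-point after extending $F$. At finitely many places one can prescribe the local Galois extension, and a nonempty Galois-stable open set in which the point lies (Moret-Bailly; see \cite[Proposition 3.1.1]{blggt}).

\smallskip\noindent\textbf{(C)} For $F$ in standard position, let $G$ be the definite unitary group of rank $m$ over $F^+$ which is quasi-split at finite places. Let $S_\lambda(U,\cO)$ be its algebraic modular forms of weight $\lambda$ and level $U$. Each automorphic representation of $G$ has a semisimple Galois representation, with Hodge--Tate numbers given by $\lambda$ and with local-global compatibility at split places. If this is irreducible, it is automorphic. Every automorphic representation of $G_F$ with multiplier $\eps^{1-m}$ which ramifies only at split places arises in this way (\cite[\S5]{lab}; see \cite[\S4]{nt}).

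\smallskip\noindent\textbf{(D)} Let $R$ be such an automorphic representation. Assume that it is irreducible on $G_{F_\infty}$, semistable above $p$, and unramified outside a finite set $S$ of split places containing those above $p$. For a finite set $Q$ of further split places, Newton and Thorne \cite[\S\S2,4]{nt} define a complete Noetherian local ring $\cP_{S\cup Q}$. It classifies conjugate self-dual determinants of $G_{F,S\cup Q}$ which lift that of $\bar R$ and are semistable with Hodge--Tate numbers in a fixed large interval. A representation over a finite ring gives a semistable determinant if, above $p$, it is a subquotient of a lattice in a semistable representation with such Hodge--Tate numbers. For every $p$ and every $\bar R$:
\begin{itemize}
\item The number of topological generators of $\cP_{S\cup Q}$ is bounded in terms of $|Q|$.
\item $\cP_{S\cup Q}$ acts on the localization of $S_\lambda(U,\cO)$ at $\bar R$, if $U$ is Iwahori above $p$ and hyperspecial outside $S\cup Q$.
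\item Let $H^1_{S\cup Q}(j)\subset H^1(G_{F^+,S\cup Q},\ad R/p^j)$ consist of the classes which are semistable above $p$. Its natural map to the $\cO/p^j$-valued tangent space of $\cP_{S\cup Q}$ at $R$ has kernel and cokernel killed by a power of $p$ independent of $j$ and $Q$.
\item $H^1_S(j)$ is killed by a power of $p$ independent of $j$. This expresses the vanishing of $H^1_f(F^+,\ad R)$, proved in \cite[Theorem A]{th1}.
\end{itemize}

\section{Local families}\label{sec:local}

\subsection{Links} A \emph{base} is the closed disc $|T|\le1$ over $E$ with finitely many open discs removed, none of them containing $0$ or $1$. Its affinoid algebra $A$ is a principal ideal domain, and $A^\circ$ denotes the power-bounded elements. We can shrink a base so as to avoid finitely many points other than $0$ and $1$. Let $K$ be a nonarchimedean local field of characteristic $0$.

\begin{definition}
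Two representations $\rho_0,\rho_1:G_K\to\GL_n(E)$ are \emph{linked} if there are a base, a finite extension $K'/K$, and a continuous $\rho:G_{K'}\to\GL_n(A)$ which specializes to $\rho_i|_{G_{K'}}$ at $T=i$, up to isomorphism. If $K$ is $p$-adic, all specializations must be semistable with the same Hodge--Tate numbers.
\end{definition}

Conjugating by a matrix in $\SL_n(E[T])$, we can make the two specializations equal to $\rho_0$ and $\rho_1$. Enlarging $K'$, we can make $\rho$ trivial modulo any given power of $p$. A tensor product of links is a link. By linear interpolation, a potentially unramified character is linked to the trivial one.

\begin{lemma}\label{away}
If $K$ is not $p$-adic, representations with the same Jordan type are linked, over the whole disc.
\end{lemma}
\begin{proof}
Conjugate so that the monodromy operators are both $N$. Enlarge $K$ so that both representations are trivial modulo $p^2$ and unipotent on inertia. For a Frobenius lift $\phi$, the matrix $(1-T)\rho_0(\phi)+T\rho_1(\phi)$ is trivial modulo $p^2$ and satisfies the same commutation relation with $N$. So it defines a link.
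\end{proof}

From now on $K$ is $p$-adic, with maximal unramified subfield $K_0=W[1/p]$. A partition $\Sigma_1\sqcup\Sigma_2$ of the embeddings $K\to E$ is \emph{balanced} if each embedding of $K_0$ has equally many extensions in the two parts. This property survives finite extension of $K$.

\begin{proposition}\label{atp}
Let $\rho_0,\rho_1$ be de Rham of dimension $n\ge2$, with the same labelled Hodge--Tate numbers and the same Jordan type. Fix a balanced partition. Then the following holds for all large $L$. If $\psi_j$ ($j=1,2$) is a de Rham character with Hodge--Tate number $L$ on $\Sigma_j$ and $0$ elsewhere, then $\rho_0\otimes(\psi_1\oplus\psi_2)$ and $\rho_1\otimes(\psi_1\oplus\psi_2)$ are linked.
\end{proposition}

\subsection{From Kisin modules to semistable families}
Fix a uniformizer $\pi$ of $K$, with Eisenstein polynomial $\mathbf e(u)$ of degree $e$. The ring $(W\otimes\cO)[[u]]$ is a product of copies of $\cO[[u]]$. Its Frobenius $\varphi$ permutes them, is $\cO$-linear, and sends $u$ to $u^p$. For $\sigma:K\to E$, let $t_\sigma$ be $u-\sigma(\pi)$ in the factor belonging to $\sigma$ and $1$ in the others. We map $u$ to $[\pi^\flat]\in A_{\inf}$, and $t\in B^+_\cris$ is the usual period.

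We recall the results of \cite[\S\S1.2, 1.3, 2.1]{kis} in covariant matrix form. Take a lattice in a semistable representation with Hodge--Tate numbers $\nu=(\nu_\sigma)$ in $[0,h]$, $h\geq1$, and filtered module $D$. It has a \emph{Kisin matrix} $M$ over $(W\otimes\cO)[[u]]$, with the following properties.
\begin{itemize}
\item $\det M$ is a unit times a product of the $t_\sigma$. The matrix $M$ has \emph{type} $\nu$, meaning that its elementary divisors over $E[[t_\sigma]]$ are $t_\sigma^{\nu_\sigma}$.
\item Modulo $\varpi$, $M$ defines the \'etale $\varphi$-module of the reduction of the lattice.
\item $b=M|_{u=0}$ is the Frobenius of $D$. There is a unique matrix $Y$ on $|u|<1$ with $Y|_{u=0}=1$ and $M\varphi(Y)=Yb$. It satisfies
\begin{equation}\label{lattice}
Y^{-1}(D\otimes B_\dR^+)=\exp(\ell N)\,\mathrm{Fil}^0(D\otimes B_\dR).
\end{equation}
\end{itemize}
Here $\ell=\pm\log(u/\pi)$, the sign depending on the convention for $N$. The factor $\exp(\ell N)$ comes from identifying $D\otimes B_\cris$ with $(D\otimes B_{\mathrm{st}})^{N=0}$.

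\begin{lemma}\label{approx}
Over a base, let $M\in M_m((W\otimes A^\circ)[[u]])$ and $N\in M_m(K_0\otimes A)$, and put $b=M|_{u=0}$. Suppose that:
\begin{enumerate}
\item At $T=i$ ($i=0,1$), $M$ and $N$ are the Kisin matrix and the monodromy operator of a semistable representation $\rho_i$.
\item $\det M$ is independent of $T$, and $M$ has the same type $\nu$ at all points.
\item $Nb=pb\varphi(N)$.
\item $M$ modulo $\varpi$ is $\varphi$-conjugate over $(W\otimes A^\circ/\varpi)((u))$ to a matrix independent of $T$.
\end{enumerate}
Then $\rho_0$ and $\rho_1$ are linked.
\end{lemma}
\begin{proof}
\emph{A period matrix.} Let $\mathbf A$ be the $(p,u)$-adic completion of $A_{\inf}\otimes_{\Z_p}A^\circ$, and $\mathbf W$ the $p$-adic completion of $\mathbf A[1/u]$. The map $\varphi-1$ is surjective on $\mathbf W/\varpi$, and $\mathbf W^{\varphi=1}=A^\circ$. By (4), Lang's theorem and successive approximation, there is $U\in\GL_m(\mathbf W)$ with $\varphi(U)=UM$.

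At each point of the base $M$ has finite height, so $U$ has entries in $A_{\inf}$ tensored with the coefficients \cite[\S2.1]{kis}. The quotient $W(\mathbb C_p^\flat)/A_{\inf}$ is topologically free over $\Z_p$. Taking coordinates in it gives functions in $A^\circ$ which vanish at every point. Hence $U\in M_m(\mathbf A)$.

The usual convergent product defines $Y$ over $A$. Then $g=UY$ has entries in $B_\cris^+\hot A$, and $\varphi(g)=gb$. By (2), $\det U$ and $\det Y$ agree, up to units of $A$, with their values at $T=0$. So, as in Kisin's comparison isomorphism at $T=0$, $U$ is invertible over $B_\dR^+\hot A$ and $\det g$ divides a power of $t$.

Put $D=(K_0\otimes A)^m$, with Frobenius $b$ and monodromy $N$, and put $\Lambda=(B_\dR^+\hot A)^m$. The module $V=g^{-1}A^m$ consists of $\varphi$-invariants and spans $(D\hot B_\cris^+)[1/t]$. It generates the lattice $\Xi=Y^{-1}\Lambda$, and $\Lambda\subset\Xi\subset t^{-h}\Lambda$.

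\emph{A nearby lattice which comes from a filtration.} The matrix $Y=M\varphi(Y)b^{-1}$ has constant type $\nu$. As $A$ is a principal ideal domain, it has a Smith normal form over each $A[[t_\sigma]]$. Thus
$$\exp(-\ell N)\Xi=f\,t^{-\nu}\Lambda,\qquad f\in\textstyle\prod_\sigma\GL_m(A[[t_\sigma]]).$$
By \eqref{lattice}, at $T=i$ this lattice is $f_it^{-\nu}\Lambda$, where $f_i\in\GL_m(K\otimes E)$ gives the Hodge filtration of $\rho_i$. Multiply $f$ on the right by the linear interpolation of the matrices $f(i)^{-1}f_i$, and shrink the base so that this is invertible. It stabilizes $t^{-\nu}\Lambda$, so we may assume $f(i)=f_i$.

The field $\overline K$ is dense in the Banach algebra $B_\dR^+/t^h$ \cite{col}. So for some finite $K'/K$ there is $f'\in\GL_m(K'\otimes A)$ as close to $f$ modulo $t^h$ as we like. After a small correction linear in $T$, we have $f'(i)=f_i$. Now $f'$ defines a filtration of type $\nu$ on $D\otimes_{K_0}K'$, which is that of $\rho_i$ at $T=i$. Its lattice is
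$$\Xi'=\exp(\ell N)f't^{-\nu}\Lambda=\gamma\,\Xi,$$
where $\gamma$ is an automorphism of $\Lambda$ close to $1$ modulo $t^h$.

\emph{Admissibility.} The fundamental exact sequence
$$0\to\Q_p\to t^{-h}(B_\cris^+)^{\varphi=p^h}\to t^{-h}B_\dR^+/B_\dR^+\to0$$
splits as a sequence of Banach spaces. Let $X$ be the set of elements of $V\hot t^{-h}(B_\cris^+)^{\varphi=p^h}$ lying in $t^{-h}\Lambda$. Equivalently, $X$ is the set of $\varphi$-invariants of $(D\hot B^+_\cris)[1/t]$ lying in $t^{-h}\Lambda$. Then $\beta:X\to t^{-h}\Lambda/\Xi$ has kernel $V$ and a continuous $A$-linear section $s$.

Let $\beta'$ be the map obtained by first applying $\gamma^{-1}$ in $t^{-h}\Lambda/\Lambda$. It is close to $\beta$, and its kernel is $V'=X\cap\Xi'$. So $1-s(\beta's)^{-1}\beta'$ is an isomorphism $V\to V'$ close to the identity. The determinant of the transition matrix is $\varphi$-invariant. It has no pole, because $V'\subset\Xi'$ and $\det\Xi'=\det\Xi$. It therefore lies in $A$, and is a unit because it is close to $1$. Hence $V'$ spans $(D\hot B_\cris^+)[1/t]$ and generates $\Xi'$.

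The group $G_{K'}$ acts continuously on $X$, through $(D\otimes B_{\mathrm{st}})^{N=0}$, and it preserves $\Xi'$. So it acts on the free $A$-module $V'$. By the previous paragraph, each specialization of $V'$ is semistable, and its filtered module is the corresponding specialization of $D$. This is the required link.
\end{proof}

\subsection{A lemma on matrices}
For an $n\times n$ matrix $X$, put $e^+(X)=\left(\begin{smallmatrix}1&X\\0&1\end{smallmatrix}\right)$ and $e^-(X)=\left(\begin{smallmatrix}1&0\\X&1\end{smallmatrix}\right)$.

\begin{lemma}\label{elem}
Let $\cR$ be either the semilocal ring of $E[T]$ at $\{0,1\}$, or $\F[T,1/f]((u))$ with $f(0)f(1)\ne0$. Put $I=T(T-1)\cR$. Let $Z\in\SL_{2n}(\cR)$, $n\ge2$, be a product of elementary and diagonal matrices with $Z\equiv1\bmod I$. After enlarging $f$ and substituting for $T$ a universal integral polynomial fixing $0$ and $1$, the matrix $Z$ is a product of matrices $e^\pm(X)$ with $X\in M_n(I)$.
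\end{lemma}
\begin{proof}
We first show that $Z$ lies in the relative elementary group $E_{2n}(\cR,I)$. For the semilocal ring this is standard, as $I$ is the radical. For the other ring, $Z$ is trivial in $K_1(\cR)$, and there is an exact sequence \cite[\S6]{mil}
$$K_2(\cR)\to K_2(\F((u)))^2\to K_1(\cR,I)\to K_1(\cR).$$
The group $K_2(\F((u)))$ is generated by symbols $\{a,y\}$ with $a\in\F[[u]]^\times$, because $\{u,u\}=\{-1,u\}$. After enlarging $f$, the element $(\{a,y\},1)$ lifts to $\{(1-T)a+T,y\}$, and similarly in the second factor. So $Z$ becomes trivial in $K_1(\cR,I)$. Since $\cR$ is Noetherian of dimension $1$ and $2n\ge4$, stability \cite[\S11]{bms} gives $Z\in E_{2n}(\cR,I)$.

Substituting $3T^2-2T^3$ for $T$ twice takes $I$ into $I^4$. By \cite{tits}, $E_{2n}(\cR,I^4)$ lies in the group generated by elementary matrices with off-diagonal entry in $I^2$. Each of these is either some $e^\pm(X)$ with $X\in M_n(I)$, or a commutator of two such matrices.
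\end{proof}

\subsection{Proof of Proposition \ref{atp}}
We construct three separate paths, satisfying conditions (3), (4) and (2) of Lemma \ref{approx} respectively. We then use $\psi_1$ and $\psi_2$ to combine them.

\emph{Step 1: Normalization.} After twisting and enlarging $K$, the $\rho_i$ are semistable, with Hodge--Tate numbers $\nu$ in $[0,h]$ and with trivial reduction. We may also assume that the $\psi_j$ are crystalline. Let $M_i,b_i,N_i$ be the matrices attached to $\rho_i$. Choose $g_i\in\SL_n(K_0\otimes E)$ such that $g_i^{-1}N_ig_i$ is a fixed Jordan matrix $N_*$, and put $b_i'=g_i^{-1}b_i\varphi(g_i)$. Then $(b_0')^{-1}b_1'$ commutes with $N_*$ and has unit determinant.

The centralizer of $N_*$ is connected. It therefore equals $\mathbb G_m\cdot C$, where $C$ is the identity component of its intersection with $\SL_n$. Multiplying $M_1$ by an element of $(W\otimes\cO)^\times$, we arrange that $(b_0')^{-1}b_1'$ lies in $C$ in each factor. This twists $\rho_1$ by an unramified character, which is harmless. An unramified extension of $K$, which only repeats the factors, makes its reduction trivial again.

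Now $\delta=\det M_1/\det M_0$ is $1$ modulo $u$. Multiplying a basis vector by $\prod_{k\ge0}\varphi^k(\delta)$, we get $\det M_1=\det M_0$. As the reductions are isomorphic, $\bar M_1=\eta_1^{-1}\bar M_0\varphi(\eta_1)$ for some $\eta_1$ over $(W\otimes\F)((u))$. Its determinant is $\varphi$-invariant, so after scaling it is $1$.

\emph{Step 2: Three paths.} Join $g_0$ to $g_1$ in $\SL_n$, and $1$ to $(b_0')^{-1}b_1'$ in $C$, by rational curves. This gives matrices $b(T),N(T)$ of rational functions, equal to $b_i,N_i$ at $T=i$, with $\det b(T)$ constant and $Nb=pb\varphi(N)$.

Write $\eta_1$ as a product of elementary matrices, and multiply their off-diagonal entries by $T$ to get $\eta(T)$. Put $M^{\mathrm{et}}(T)=\eta(T)^{-1}\bar M_0\varphi(\eta(T))$.

For the third path, work in one factor $\cO[[u]]$. Suppose that $M_i$ has corank $d>0$ at $u=\sigma(\pi)$. Then $M_i=g\,\diag(t_\sigma1_d,1_{n-d})M'$ with $g\in\GL_n(\cO)$. The type of $M'$ is obtained by lowering the nonzero entries of $\nu_\sigma$ by one. Iterating,
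$$M_i=g_{i,0}d_1g_{i,1}\cdots d_kg_{i,k},\qquad g_{i,j}\in\GL_n(\cO[[u]]),$$
with diagonal matrices $d_j$ independent of $i$. Interpolate the $g_{i,j}$ linearly. They are invertible over $\cO[T,1/f][[u]]$, for some $f$ with $f(0),f(1)\in\cO^\times$. Let $M(T)$ be the resulting product, with one column rescaled by a unit to make the determinant constant. By the Cauchy--Binet formula, the minors of $M(T)$ vanish at $t_\sigma=0$ to at least the orders required by $\nu_\sigma$. These orders are attained at $T=0$ and $T=1$. So $M(T)$ has type $\nu$ on some base.

\emph{Step 3: Correction.} The matrices
$$Z^{\mathrm{et}}=\bar M(T)^{-1}M^{\mathrm{et}}(T),\qquad Z^{\mathrm{cr}}=(M(T)|_{u=0})^{-1}b(T)$$
have determinant $1$ and equal $1$ at $T=0,1$. They are products of elementary and diagonal matrices, since this holds for all invertible matrices over $\F((u))$, over $\F[T,1/f][[u]]$ and over a semilocal ring. Apply Lemma \ref{elem}, making its substitution in all three paths. We get
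$$Z^*\oplus Z^*=\prod_{j=1}^Je_j(X_j^*)\qquad(*=\mathrm{et},\mathrm{cr}),$$
where the $e_j$ are alternately $e^+$ and $e^-$, and the $X_j^*$ vanish at $T=0,1$. Shrink the base to avoid all poles.

For an integer $L_0$, put $a_i=\prod_{\sigma\in\Sigma_i}t_\sigma^{L_0}$ ($i=1,2$) and $\Psi_0=a_11_n\oplus a_21_n$. The partition is balanced. So $a_1\equiv a_2\equiv u^{eL_0/2}$ modulo $\varpi$, and $a_1(0)/a_2(0)$ is a unit. Write $y_j=x_j/a_1$ if $e_j=e^+$, and $y_j=x_j/a_2$ if $e_j=e^-$. We claim that, for large $L_0$, there are $x_j\in\mathbf e^hM_n((W\otimes A^\circ)[[u]])$ vanishing at $T=0,1$ such that
$$y_j\equiv X_j^{\mathrm{et}}\bmod\varpi,\qquad y_j|_{u=0}=(a_1(0)/a_2(0))^{\mp j}X_j^{\mathrm{cr}}\quad\text{for }e_j=e^\pm.$$
Indeed, for large $L_0$ the value prescribed for $x_j$ modulo $\varpi$ is divisible by $u^{eh+1}$, and the value prescribed at $u=0$ is divisible by $\varpi\mathbf e(0)^h$. So we can take $x_j=\mathbf e^h(ux_j'+\varpi x_j'')$.

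Let $L\ge JL_0$, and let $\Psi$ be the block scalar Kisin matrix of $\psi_1^{\oplus n}\oplus\psi_2^{\oplus n}$. Put
$$\Theta=\Big(\prod_{j=1}^J\Psi_0e_j(y_j)\Big)\,(\Psi_0^{-J}\Psi),\qquad \widetilde M=(M(T)\oplus M(T))\,\Theta.$$
Each factor $\Psi_0e_j(y_j)$ is integral, and so is $\Psi_0^{-J}\Psi$. Moving the $\Psi_0$ to the right shows that
$$\widetilde M\equiv(M^{\mathrm{et}}\oplus M^{\mathrm{et}})\Psi\bmod\varpi,\qquad\widetilde M|_{u=0}=(b\oplus b)\Psi|_{u=0}.$$
At $T=i$ we have $\widetilde M=(M_i\oplus M_i)\Psi$, and $\det\widetilde M$ is constant. So $\widetilde M$ and $N\oplus N$ satisfy the hypotheses of Lemma \ref{approx}, provided that the type is constant.

To check this, take a point of the base and, by symmetry, $\sigma\in\Sigma_1$. Work over the power series ring in $t_\sigma$. The matrix $\Theta$ is block diagonal modulo $t_\sigma^h$, and its lower right block $\Theta_{22}$ is invertible. Hence
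$$\Theta=e^+(y)(\Theta'\oplus\Theta_{22})e^-(y'),\qquad y\equiv y'\equiv0\bmod t_\sigma^h.$$
The product formula shows that $t_\sigma^L\Theta^{-1}$ is integral and that $\det\Theta$ vanishes to order $nL$. So $\Theta'$ is $t_\sigma^L$ times an invertible matrix. Finally, $(M\oplus M)e^+(y)=e^+(MyM^{-1})(M\oplus M)$, and $MyM^{-1}$ is integral because $t_\sigma^hM^{-1}$ is. Thus $\widetilde M$ has the type of $t_\sigma^LM\oplus M$, which is constant. \qed

\section{Moving automorphy along a family}\label{sec:transfer}

\subsection{} The goal of this section is the following theorem.

\begin{theorem}\label{transfer}
Let $R_0,R_1:G_F\to\GL_m(E)$ be finitely ramified and polarizable with sign $+1$, with the same multiplier. Suppose that:
\begin{enumerate}
\item $R_0$ is automorphic.
\item $R_0$ and $R_1$ have the same semisimplified reduction.
\item $R_0$ and $R_1$ are linked at every finite place.
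\item For $i=0,1$, the algebra $M_m(E)$ is spanned by those $R_i(\sigma)$, $\sigma\in G_{F_\infty}$, which are semisimple and for which $R_{1-i}(\sigma)$ has distinct eigenvalues.
\end{enumerate}
Then $R_1$ is automorphic after extending $F$.
\end{theorem}

By (4), both $R_i$ are absolutely irreducible on $G_{F_\infty}$. We twist so that the multiplier is $\eps^{1-m}$ on $G_F$. We begin with three lemmas. The first is a variant of the potential solution of the inverse Galois problem in \cite[\S3]{cal}.

\begin{lemma}\label{embed}
Let $G_{F^+}\to\fG$ be a continuous surjection onto a compact $p$-adic Lie group, possibly finite. Let $\widetilde\fG\to\fG$ be a surjection of profinite groups with finite kernel. Suppose that the image of each complex conjugation lifts to an element of square $1$. After extending $F$, there is a surjective lift $G_{F^+}\to\widetilde\fG$.
\end{lemma}
\begin{proof}
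Divide $\widetilde\fG$ by an open normal subgroup which lies in its Frattini subgroup and meets the kernel trivially. This reduces us to finite groups, say $\fG=\Gal(L/F^+)$. Let $X$ be the open subset of a faithful permutation representation on which $\widetilde\fG$ acts freely. The variety $(X\times\mathrm{Spec}\,L)/\widetilde\fG$ over $F^+$ is smooth and geometrically connected. A point of it over an extension field gives a lift over that field, and by Hilbert's Theorem 90 every lift arises in this way. Over a local field, the conjugacy class of the lift is locally constant.

Apply (B) with the given lifts at the real places. For each $g\in\widetilde\fG$, also prescribe an unramified lift with Frobenius $g$ at a suitable finite place, with trivial local extension. The image of the resulting global lift meets every conjugacy class, so it is all of $\widetilde\fG$.
\end{proof}

\begin{lemma}\label{scalar}
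Given finitely many absolutely irreducible $p$-adic representations of $G_F$, the character $\eps$ has infinite image on the subgroup where they are all scalar.
\end{lemma}
\begin{proof}
Otherwise $\log\eps$ gives a nonzero $G_F$-invariant functional on the Lie algebra of their joint projective image. This Lie algebra is a submodule of a sum of trace-zero adjoint representations. That sum is semisimple and has no invariants, which is a contradiction.
\end{proof}

\begin{lemma}\label{lattices}
After conjugation and enlarging $E$, the $R_i$ extend to homomorphisms $G_{F^+}\to\cG_m(\cO)$ which agree modulo $\varpi$.
\end{lemma}
\begin{proof}
Take a stable lattice and its dual, with bases $(v_k)$ and $(\varpi^{a_k}v_k)$. Their midpoint, with basis $(\varpi^{a_k/2}v_k)$, is canonically determined by the pair. So it is stable and self-dual.

In its reduction over $\overline\F_p$, choose a maximal isotropic subrepresentation $X$ and a composition series of $X$. Complete this to a self-dual flag, and lift a cocharacter splitting the flag. Conjugating by its value at a small fractional power of $\varpi$ replaces the reduction, with its pairing, by the associated graded. The space $X^\perp/X$ has no isotropic subrepresentation, so it is an orthogonal sum of pairwise non-isomorphic irreducibles. The rest of the graded object is semisimple and hyperbolic. An object of this shape is determined up to isometry by its underlying representation. Hypothesis (2) now gives the result.
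\end{proof}

\subsection{A family modulo a fixed power of $p$}
Put $R_T(\sigma)=(1-T)R_0(\sigma)+TR_1(\sigma)\in\cG_m(\cO\langle T\rangle)$, interpolating in the $\GL_m$ coordinate. This need not be a homomorphism. It does send complex conjugations to involutions, because these correspond to symmetric matrices.

\emph{The curve.} Choose a base on which all the links are defined; by Lemma \ref{away}, only finitely many places matter. Choose finitely many $\sigma\in G_{F_\infty}$ which witness (4) for both values of $i$. Pass to a smooth connected finite cover of the base on which the characteristic polynomials of these $R_T(\sigma)$ split. Choose $E$-points $x_0,x_1$ of the cover above $0,1$.

Suppose that $\sigma$ is a witness for $i$, and that $\alpha$ is an eigenvalue of $R_i(\sigma)$. Factor the characteristic polynomial of $R_T(\sigma)$ as $P'P''$, where $P'$ collects the roots equal to $\alpha$ at $x_i$. The factors are coprime at both $x_0$ and $x_1$. List the triples so obtained as $(\sigma_a,P_a',P_a'')$. Let $e_a$ be the projector onto $\ker P_a'(R_T(\sigma_a))$ along $\ker P_a''(R_T(\sigma_a))$.

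By (4), the $e_a$ span the matrix algebra at both $x_0$ and $x_1$. Remove small discs around finitely many other points. We obtain a smooth connected affinoid curve, whose algebra we now call $A$, on which the resultants $\Res(P_a',P_a'')$ are units and the $e_a$ span $M_m(A)$.

\emph{Compact coefficients.} We work over subrings $\cA\subset A^\circ$ which are topologically generated over $\cO$ by a compact set of topologically nilpotent elements. Such a ring has finite image in each $A^\circ/p^k$. It is therefore compact, and it is local with residue field $\F$. Any compact subset of $p^{k+1}A^\circ$ lies in $p^k\cA$ once $\cA$ is large enough. Let $\cJ\subset\cA$ be the ideal of functions vanishing at $x_0$ and $x_1$. Then $\cJ\cap p^k\cA=p^k\cJ$.

The entries of $R_T$ are constant modulo topologically nilpotent elements. By connectedness, so are the coefficients of $P_a'$ and $P_a''$. Choose $\cA$ containing all of these, and an integer $\kappa_0\ge1$, so that the following hold for $\cA$ and for all larger such rings.
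\begin{enumerate}
\item[(H1)] The resultants divide $p^{\kappa_0}$. The matrices $p^{\kappa_0}e_a$ lie in $M_m(\cA)$, and their span contains $p^{2\kappa_0}M_m(\cA)$.
\item[(H2)] If $\Phi\equiv R_T(\sigma_a)$ modulo $p^{\kappa_0}$, then Hensel's lemma deforms $P_a'P_a''$ to a factorization of the characteristic polynomial of $\Phi$, with the same resultant up to a unit. For its projector $e(\Phi)$, the matrix $p^{\kappa_0}e(\Phi)$ is integral, and modulo any $p^k$ it depends only on $\Phi$ modulo $p^k$.
\end{enumerate}
By Lemma \ref{scalar}, choose $z\in G_F$ with both $R_i(z)$ scalar and $\eps(z)\ne1$. Choose $\kappa$ such that $2p^{2\kappa_0}(\eps(z)-1)$ divides $p^\kappa$, and put $N=2\kappa+1$. These constants stay fixed when we extend $F$ or enlarge $\cA$.

\emph{Extending the field.} Let $\fG$ be the image of $G_{F^+}$ under $(R_0,R_1,\eps)$. Let $\widetilde\fG\subset\fG\times\cG_m(\cO[T]/p^{N+1})$ be generated by the pairs $\tilde\sigma=(\sigma,R_T(\sigma))$. The second coordinates have entries in the finite subring generated by $\cO$ and $\varpi T$. So $\widetilde\fG\to\fG$ has finite kernel, and Lemma \ref{embed} gives a surjection $G_{F^+}\to\widetilde\fG$. Its second coordinate is a homomorphism $\bar\rho$ with finite image, which specializes to $R_i$ modulo $p^{N+1}$ at $T=i$.

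Extend $F$ by (A), and then solubly. We arrange that $R_0$ is automorphic and that $F$ is in standard position. We also arrange that there is a finite set $S$ of split places as follows. It contains the places above $p$, at least one other place, and all places where $R_0$, $R_1$ or $\bar\rho$ ramifies. For $v\in S$, with decomposition group $G_v$, the restriction $\bar\rho|_{G_v}$ is trivial, and there is a link $\rho_v:G_v\to\GL_m(A^\circ)$ which is trivial modulo $p^{N+1}$ and equals $R_i|_{G_v}$ at $x_i$.

Add to $R_T$ a locally constant lift of $\bar\rho-R_T$ which is divisible by $T(T-1)$. This gives a continuous map $\rho_N$ on $G_{F^+,S}$ which lifts $\bar\rho$ and equals $R_i$ at $x_i$. For real $v$, a symmetric such lift gives a homomorphism $\rho_v$ on $G_v$ with the same properties. Enlarge $\cA$ so that these maps take values in $\cG_m(\cA)$, and so that their congruences modulo $p^{N+1}A^\circ$ hold modulo $p^N\cA$. Thus:
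\begin{itemize}
\item Modulo $p^N\cJ$, the map $\rho_N$ is a homomorphism, and it agrees with $\rho_v$ on $G_v$ for $v\in S$ and for $v$ real.
\item Modulo $p^N\cA$, it factors through $\bar\rho$. It takes the value $R_T(\sigma_a)$ at $\tilde\sigma_a$ and a scalar value at $\tilde z$.
\end{itemize}
From now on $F$, $S$ and $\cA$ are fixed.

\subsection{Lifting the family}
Let $\mathcal W=M_m(\cJ/p^{\kappa+1}\cJ)$, a profinite module with the adjoint action through $\rho_N$. Let $\mathcal W^*$ be its discrete Tate dual. The action on $\mathcal W^*$ has finite image, and $\mathcal W^*$ has finite exponent. By class field theory, there is a finite quotient $\Omega$ of $G_{F^+,S}$ through which $\bar\rho$ and all cocycles with values in $\mathcal W^*$ factor.

Let $j\ge N$. Consider each pair $(a,\omega)$ such that $\omega\in\Omega$ is the image of an element of $G_F$ lying over $\tilde\sigma_a$. For each pair choose a new place $v\notin S$, split in $F$, with a Frobenius lift $\phi_v$ mapping to $\omega$ and with norm $q_v\equiv1\bmod p^{j+\kappa+1}$. This is possible because $\eps(\sigma_a)=1$. Call the set of these places $Q$. It depends on $j$, but its size does not.

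For $v\in Q$, let $\tau_v$ be a generator of tame inertia. Let $L_v$ be the group of tame cocycles $G_v\to\mathcal W$ whose value at $\tau_v$ lies in $\cJ\cdot p^{\kappa_0}e_a$. It contains the unramified cocycles, and every such value at $\tau_v$ occurs. Let $H^2_c(\mathcal W)$ denote the cohomology of $G_{F^+,S\cup Q}$ with compact supports at $S$, $Q$ and the real places.

\begin{lemma}\label{dual}
The quotient of $H^2_c(\mathcal W)$ by the image of $\bigoplus_{v\in Q}L_v$ is killed by $p^\kappa$.
\end{lemma}
\begin{proof}
By Poitou--Tate duality \cite[Chapter 5]{nek}, this quotient is dual to the group of $x\in H^1(G_{F^+,S\cup Q},\mathcal W^*)$ orthogonal to all the $L_v$. Such an $x$ is unramified at $Q$, and $x(\phi_v)$ annihilates $\cJ p^{\kappa_0}e_a$. By the choice of $Q$, it follows that $x(\sigma)$ annihilates $\cJ p^{\kappa_0}e_a$ for every $\sigma$ over $\tilde\sigma_a$.

If $\gamma$ lies in the kernel of $G_{F^+}\to\widetilde\fG$, then $x(\gamma)=x(\gamma\sigma)-x(\sigma)$. So $x(\gamma)$ annihilates $\cJ p^{\kappa_0}e_a$ for all $a$, and (H1) gives $p^{2\kappa_0}x(\gamma)=0$. Hence $p^{2\kappa_0}x$ is inflated from $\widetilde\fG$. The element $\tilde z$ is central in the image of $G_F$, which has index $2$, and it acts on $\mathcal W^*$ by $\eps(z)$. Therefore $2(\eps(z)-1)$ kills $H^1(\widetilde\fG,\mathcal W^*)$.
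\end{proof}

\begin{lemma}\label{lift}
There is a continuous map $\rho:G_{F^+,S\cup Q}\to\cG_m(\cA)$, with the given multiplier and equal to $R_i$ at $x_i$, which has the following properties modulo $p^j\cJ$. It is a homomorphism. For $v\in S$ or $v$ real, its restriction to $G_v$ is conjugate to $\rho_v$. For $v\in Q$, its restriction is tame and is given by
$$\phi_v\mapsto\Phi_v,\qquad\tau_v\mapsto1+y_ve(\Phi_v),$$
where $\Phi_v\equiv R_T(\sigma_a)\bmod p^{\kappa+1}\cA$ and $y_v\in p^{\kappa+1+\kappa_0}\cJ$.
\end{lemma}
\begin{proof}
For $v\in Q$, any such pair $(\Phi_v,y_v)$ defines a homomorphism $\rho_v$ modulo $p^{j+\kappa+1}\cJ$, by the congruence on $q_v$. By induction on $k$, for $N\le k\le j$, we construct $\rho_k$ with the stated properties modulo $p^k\cJ$. We start with $\rho_N$, $\Phi_v=\rho_N(\phi_v)$ and $y_v=0$. All changes will lie in $p^{\kappa+1}\cJ$, so the action on $\mathcal W$ does not change.

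Given $\rho_k$ and the current local representations $\rho_v$, write
$$\rho_k(g)\rho_k(g')=(1+p^ko(g,g'))\rho_k(gg'),\qquad\rho_k|_{G_v}=(1+p^ko_v)\rho_v.$$
Modulo $p^{\kappa+1}$, $o$ is a $2$-cocycle with values in $\mathcal W$, and $o|_{G_v}=do_v$. These data define a class in $H_c^2(\mathcal W)$. By Lemma \ref{dual}, there is a cochain $\beta$ with $p^\kappa o=d\beta$ such that $p^\kappa o_v-\beta|_{G_v}$ is a coboundary for $v\in S$ or $v$ real, and lies in $L_v$ for $v\in Q$.

Lift $\beta$ continuously to $M_m(\cJ)$ and put $\rho_{k+1}=(1-p^{k-\kappa}\beta)\rho_k$. Since $2(k-\kappa)\ge k+1$, this is a homomorphism modulo $p^{k+1}\cJ$, and
$$\rho_{k+1}|_{G_v}\equiv\big(1+p^{k-\kappa}(p^\kappa o_v-\beta)\big)\rho_v\bmod p^{k+1}\cJ.$$
A coboundary is absorbed by conjugating $\rho_v$. Suppose that $v\in Q$, and that the cocycle takes the values $X$ at $\phi_v$ and $y'p^{\kappa_0}e_a$ at $\tau_v$. Multiply $\Phi_v$ on the left by $1+p^{k-\kappa}X$, and multiply $1+y_v$ by $1+p^{k-\kappa+\kappa_0}y'$. There are two errors, coming from $e_a-e(\Phi_v)$ and from the change in $e(\Phi_v)$. By (H2) and the conditions on $\Phi_v$ and $y_v$, both lie in $p^{k-\kappa}p^{\kappa+1}\cJ=p^{k+1}\cJ$.
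\end{proof}

\subsection{Automorphic forms}
Let $\lambda$ be the weight of $R_0$. Choose a level $U$ at which $R_0$ occurs, Iwahori above $p$ and hyperspecial outside $S$. Take it small enough at the other places of $S$ that all arithmetic stabilizers are trivial. Write $H(U)$ for $S_\lambda(U,\cO)$ localized at $\bar R_0$, and similarly for other levels.

For $v\in Q$, put $d=\deg P_a'$. Let $U_{0,v}$ be the parahoric subgroup of type $(d,m-d)$. The determinant of the first block maps it onto the quotient $\Delta_v$ of order $p^j$ of the multiplicative group of the residue field. Let $U_{1,v}$ be the kernel, and let $\delta_v\in\Delta_v$ correspond to $\tau_v$ by class field theory. This defines levels $U_1\subset U_0\subset U$. Put $\Delta=\prod\Delta_v$ and $H=H(U_1)$, and let $\fa\subset\cO[\Delta]$ be the augmentation ideal. As usual, $H$ is free over $\cO[\Delta]$, and the trace identifies $H/\fa H$ with $H(U_0)$, compatibly with the operators below.

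Let $\varpi_v$ be the uniformizer corresponding to $\phi_v$. The double cosets of $\diag(\varpi_v1_i,1_{m-i})$, for $1\le i\le d$, give operators which commute with each other and with $\Delta$. For a smooth representation $\pi_v$, the space $\pi_v^{U_{1,v}}$ maps isomorphically to the corresponding invariants in the Jacquet module for $\GL_d\times\GL_{m-d}$. Up to powers of $q_v^{1/2}$, our operators become the standard Hecke operators of $\GL_d$ \cite[\S\S6--7]{bk}. We normalize them to be the coefficients of the monic polynomial $P_v'$ giving the characteristic polynomial of $\phi_v$ on the part of the parameter belonging to $\GL_d$.

Let $C$ be the polynomial ring over $\cP_{S\cup Q}[\Delta]$ in the coefficients of the $P_v'$. It acts on $H$. Let $P_v$ be the universal characteristic polynomial of $\phi_v$, and $P_v''$ its quotient on Euclidean division by $P_v'$. Put
$$f_v=\Res(P_v',P_v'')\,\Res(P_v'(q_vX),P_v''(X))\,\Res(P_v'(X),P_v''(q_vX)),\qquad f=\prod_{v\in Q}f_v^{m!}.$$
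Let $\fr\subset C$ be the ideal generated by the coefficients of the $P_v-P_v'P_v''$ and by the elements
$$\tr\big(\gamma P_v'(\phi_v)(\tau_v-1)\big),\qquad\tr\big(\gamma P_v''(\phi_v)(\tau_v-\delta_v)\big)\qquad(\gamma\in G_F,\ v\in Q).$$

\begin{lemma}\label{hecke}
We have $f\fr H=0$. Moreover, $fH(U_0)$ involves only automorphic representations which are unramified at $Q$.
\end{lemma}
\begin{proof}
Fix an automorphic representation $\pi$, a place $v\in Q$ and a character $\chi$ of $\Delta_v$. The $\chi$-part of $\pi_v^{U_{1,v}}$ has dimension at most $m!$. So $f_v^{m!}$ kills its generalized eigenspaces on which $f_v$ has eigenvalue $0$.

Consider any other generalized eigenspace. It comes from a subquotient $\pi'\otimes\pi''$ of the Jacquet module, where $\pi''$ is unramified and $\pi'$ is a twist by $\chi$ of an unramified representation. The Frobenius polynomials of $\pi'$ and $\pi''$ are $P_v'$ and $P_v''$. Since $f_v\ne0$, their cuspidal supports are disjoint, and no two characters, one from each, have ratio $|\cdot|^{\pm1}$.

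The summand of the Jacquet module with these supports has an irreducible quotient. Its parabolic induction is irreducible \cite[\S8]{zel}, and therefore equals $\pi_v$. The geometric lemma now shows that the summand is irreducible. So $\pi_v=\pi'\times\pi''$, and the generalized eigenspace is a line. If $\chi=1$, then $\pi_v$ is unramified. In all cases, local-global compatibility and the Cayley--Hamilton theorem show that the generators of $\fr$ belonging to $v$ vanish on this line.
\end{proof}

The map $\rho$ of Lemma \ref{lift}, the factorizations of (H2), and the rule $\delta_v\mapsto1+y_v$ define a homomorphism
$$\xi:C/\fr\to\cA/p^j.$$
The relations $\fr$ are immediate from the form of $\rho|_{G_v}$ for $v\in Q$. To see semistability, note that by compactness each open ideal of $\cA$ contains the intersection of the kernels of finitely many specializations. So for $v\mid p$, each finite quotient of $\rho_v$ is a subquotient of a finite sum of semistable lattices with the Hodge--Tate numbers of $R_0$.

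At $x_i$, the map $\xi$ is the reduction of a homomorphism $C/(\fr,\fa)\to\cO$, given by $R_i$ and the factorizations for the $\Phi_v(x_i)=R_i(\phi_v)$. We call this the point $R_i$. In what follows, \emph{bounded} means bounded independently of $j$. By (H1), (H2) and the congruence on $q_v$, the values $f(R_0)$ and $f(R_1)$ have bounded valuation.

\begin{lemma}\label{tangent}
The cotangent space of $C/(\fr,\fa,p^j)$ at $R_0$ is killed by a bounded power of $p$.
\end{lemma}
\begin{proof}
Take an $\cO/p^j$-valued tangent vector. We may multiply it by a bounded power of $p$ at each of the following steps. By (D), its restriction to $\cP_{S\cup Q}$ comes from a cocycle $x$ with class in $H^1_{S\cup Q}(j)$. The relations $\fr$, with $\delta_v=1$, give
$$\tr\big(R_0(\gamma)P_v'(R_0(\phi_v))x(\tau_v)\big)=\tr\big(R_0(\gamma)P_v''(R_0(\phi_v))x(\tau_v)\big)=0$$
for all $\gamma$. The resultant divides $p^{\kappa_0}$, and the $R_0(\gamma)$ span a fixed lattice in $M_m(E)$. So we may assume that $x(\tau_v)=0$ for all $v\in Q$. The class of $x$ then lies in $H^1_S(j)$, and by (D) we may assume it is zero. Now $P_v$ does not vary. The equation $P_v=P_v'P_v''$ shows that the variation of $P_v'$ is killed by the resultant.
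\end{proof}

\subsection{Proof of Theorem \ref{transfer}}
Suppose that $R_1$ does not occur in $H(U)$. Then some $h\in\cP_S$ kills $H(U)$ and has $h(R_1)\ne0$. For each large $j$, lift $h$ to $\cP_{S\cup Q}$. By Lemma \ref{hecke}, $fh$ kills $H(U_0)$. Thus
\begin{equation}\label{kill}
fhH\subset\fa H.
\end{equation}

\emph{An eigenvector.} Put $B=C\hot_{\cO[\Delta]}\cA/p^j$, where we complete only in the generators of $\cP_{S\cup Q}$. This ring acts on the finite free $\cA/p^j$-module $H_\cA=H\otimes_{\cO[\Delta]}\cA/p^j$. Let $\mathfrak I$ be the kernel of the map $B/\fr B\to\cA/p^j$ given by $\xi$. By (D), it has a bounded number of generators, of the form $X-\xi(X)$.

The specialization of $\mathfrak I/\mathfrak I^2$ at $x_0$ is the cotangent space of Lemma \ref{tangent}. Fitting ideals annihilate their modules and commute with base change. So there is $\eta\in B$ which annihilates $\mathfrak I$ and whose value at $(R_0,x_0)$ is a bounded power of $p$.

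The automorphic representation attached to $R_0$ is an irreducible unramified principal series at each $v\in Q$. So $H(U_0)$ contains an eigenvector $w_0$ for the point $R_0$ which is not divisible by $\varpi$. Lift it to $w\in H$, and put
$$w'=f\eta w\in H_\cA.$$
Since $f\fr H=0$, the ring $C$ acts on $w'$ through $\xi$. At $x_0$, the vector $w'$ is $w_0$ times a scalar of bounded valuation. Hence one coordinate of $w'$ lifts to a function $a_j\in\cA$ such that $a_j(x_0)$ has bounded valuation.

\emph{Vanishing near $x_1$.} Fix an integer $b$, independent of $j$, greater than the valuation of $f(R_1)h(R_1)$. There are infinitely many points $x$ of the curve with $|a(x)-a(x_1)|\le|p^b|$ for all $a\in A^\circ$. Let $x$ be one of them, and let $j>b$.

The operator $fh$ acts on $w'(x)$ by the scalar $\xi(fh)(x)$, which has valuation less than $b$. By \eqref{kill}, it also acts by a matrix whose entries are values at $x$ of elements of $\cJ$. These are divisible by $p^b$. It follows that $w'(x)\equiv0$, and so $a_j(x)\equiv0$, modulo $p^{j-b}$.

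Since $\cA$ is compact, a subsequence of the $a_j$ converges to some $a\in\cA$. We have $a(x_0)\ne0$, while $a$ has infinitely many zeros. This is impossible on a smooth connected affinoid curve. So $R_1$ occurs in $H(U)$. Being irreducible, it is automorphic by (C). \qed

\section{Constructing two auxiliary Galois representations}\label{sec:aux}

\subsection{A representation with prescribed local invariants}

\begin{proposition}\label{model}
Let $r$ satisfy (1)--(3) of Theorem \ref{main}, with $n\ge2$ and with multiplier $\eps^{1-n}$ on $G_F$. After extending $F$, there is an automorphic $r':G_F\to\GL_n(\Qbar_p)$ with the same multiplier and labelled Hodge--Tate numbers as $r$, and with the same Jordan type at every finite place. We can arrange that the Zariski closure of $r'(G_F)$ contains $\SL_n$.
\end{proposition}
\begin{proof}
Choose a prime $l\ne p$ with $l\ge2(n+1)$ at which $F$ and $r$ are unramified. Fix identifications $\Qbar_l\cong\mathbb C\cong\Qbar_p$. Consider the extension of $\Gal(F(\zeta_l)/F^+)$ by $\GL_n(\F_l)$ which is pulled back from $\cG_n(\F_l)$ by the required multiplier and component. Complex conjugations lift to $\jmath$. Lemma \ref{embed} gives $\bar\varrho:G_{F^+}\to\cG_n(\F_l)$ with $\bar\varrho(G_{F(\zeta_l)})=\GL_n(\F_l)$.

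Let $S$ contain the places above $lp$ and those where $r$ or $\bar\varrho$ ramifies, and put $F$ in standard position. We choose $l$-adic representations $\varrho_v$ for $v\in S$. Above $l$, take a sum of crystalline characters with the Hodge--Tate numbers of $r$, transported by our identifications. Elsewhere, including above $p$, take a pure representation with the Jordan type of $r$ at $v$. A sum of unramified twists of symmetric powers of the Tate module of a Tate curve will do. After a soluble extension, $\bar\varrho|_{G_v}$ and the reduction of $\varrho_v$ are both trivial.

By \cite[Theorem 4.3.1]{blggt}, $\bar\varrho$ has a lift $\varrho$ with the required multiplier, unramified outside $S$, such that $\varrho|_{G_v}$ and $\varrho_v$ lie on a common component of the local lifting space for each $v\in S$. Above $l$, this means the crystalline lifting space. By \cite[Theorem 4.5.1]{blggt}, $\varrho$ is automorphic after extending $F$. For $v\nmid l$, both $\varrho|_{G_v}$ and $\varrho_v$ are therefore pure, so each lies on a unique component. They then have isomorphic restrictions to inertia \cite[Lemmas 1.3.2 and 1.3.4]{blggt}. Let $r'$ be the $p$-adic member of the compatible system of $\varrho$. By (A), it has the required local invariants.

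The representation $\ad^0\varrho$ is irreducible, since its reduction is. It has infinite image, since it has nonzero Hodge--Tate numbers. So the Zariski closure of the image of $\varrho$ contains $\SL_n$. The semisimple rank of this closure is constant in a compatible system \cite[Theorem 3.19, Remark 3.22]{hui}. The only connected semisimple subgroup of $\GL_n$ of rank $n-1$ is $\SL_n$, so the same holds for $r'$.
\end{proof}

\subsection{Realizing regular representations in the Dwork family}

\begin{proposition}\label{dwork}
Let $L/F^+$ be a finite Galois extension containing $F$, let $q\ne p$ be a prime, and let $b$ be an integer. After extending $F$, there is an automorphic $s:G_F\to\GL_d(\Qbar_p)$, for some $d$, such that:
\begin{enumerate}
\item For each representation $X$ of the original group $\Gal(L/F)$ over $\overline\F_p$, the representations $X\otimes\bar s$ and $\bar s^{\oplus\dim X}$ have the same semisimplification.
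\item At some place $w$ above $q$, the Jordan type of $s$ is a single block.
\item At each embedding, any two Hodge--Tate numbers of $s$ differ by more than $b$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\Gamma=\Gal(L/F^+)$ and $\Gamma'=\Gal(L/F)$. Let $d$ be a large multiple of $24pq|\Gamma|$. We use the invariant part of the cohomology of the Dwork family $\sum_{i=0}^dX_i^{d+1}=(d+1)t\prod X_i$, whose properties are established in \cite[\S1]{hsbt}. It has rank $d$ and is symplectic with multiplier $\eps^{1-d}$. Its fibres form pure compatible systems with Hodge--Tate numbers $0,\dots,d-1$. At a place above $q$ where $t$ is not integral, inertia acts with a single Jordan block. Geometrically, the local system descends along $t\mapsto t^{d+1}$, with local monodromies satisfying $\gamma_0\gamma_1\gamma_\infty=1$. The eigenvalues of $\gamma_0$ are the nontrivial $(d+1)$th roots of unity, $\gamma_1$ is a transvection, and $\gamma_\infty$ is unipotent.

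\emph{Monodromy modulo $p$.} We recall the argument; compare \cite{ghk,yam}. Let $V$ be the local system modulo $p$, and $\Gamma_V$ its geometric monodromy group on the $t$-line. This is the normal subgroup of $\langle\gamma_0,\gamma_\infty\rangle$ generated by $\gamma_1$. It is the whole group, because $\gamma_0$ and $\gamma_\infty$ have coprime orders. Given an invariant subspace, $\gamma_1$ is trivial on it or on the quotient. Since $\gamma_0^{-1}$ and $\gamma_\infty$ have no common eigenvalue, $V$ is irreducible. The fixed spaces of $\gamma_1$ and $\gamma_\infty$ therefore meet trivially, so $\gamma_\infty$ is a single Jordan block.

By McLaughlin's classification \cite{mcl}, $\Gamma_V=\Sp_d(\F_p)$ if $p$ is odd. If $p=2$, it is $\Sp_d(\F_2)$, $\mathrm O_d^\pm(\F_2)$, $S_{d+1}$ or $S_{d+2}$. In that case the order of $\gamma_\infty$ is a power of $2$ which is at least $d$, and hence exceeds $d+2$. This excludes the symmetric groups. The type of a nondegenerate $\gamma_0$-invariant quadratic form depends only on the $\gamma_0$-module: dual pairs of constituents are hyperbolic, and each self-dual constituent has minus type. Our module is that of the vectors of even weight in $\F_2^{d+1}$. It has plus type, because $d+1\equiv1\bmod8$. So $\Gamma_V$ is $\Sp_d(\F_2)$ or $\mathrm O^+_d(\F_2)$. The arithmetic monodromy group lies in $\Sp_d(\F_2)$ and normalizes $\Gamma_V$, so it equals $\Gamma_V$.

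\emph{The residual representation.} We choose a $\Gamma$-set $\Omega$ of size $d/2$ on which $\Gamma'$ acts freely, and a representation $Y$ of $G_{F^+}$.

If $p$ is odd, take any such $\Omega$, and let $Y=\F_p^\Omega\oplus\F_p^\Omega(1-d)$ with its symplectic form. All involutions of multiplier $-1$ are conjugate under $\Sp_d(\F_p)$. So at each real place, $Y$ is isomorphic to any real fibre of $V$.

Suppose $p=2$. Complex conjugation acts on the fibres at $t\gg0$ and at $t\ll0$. Transported to one fibre near $\infty$, these two involutions have product conjugate to $\gamma_\infty^{\pm(d+1)}$, whose fixed space is a line. Each has a fixed space of dimension at least $d/2$, so for one of them, say $c_*$, the dimension is exactly $d/2$. Such involutions form two conjugacy classes in $\Gamma_V$, according to whether $\langle y,c_*y\rangle$ vanishes identically \cite[\S\S7--8]{as}.

Let $Y=\F_2^\Omega\oplus\F_2^\Omega$, with quadratic form $(y_1,y_2)\mapsto y_1\cdot y_2$. Let $\Gamma$ act through $\Omega$, with the elements outside $\Gamma'$ also exchanging the summands. A complex conjugation $c_v$ has fixed space of dimension $d/2$. The function $\langle y,c_vy\rangle$ vanishes identically if and only if $c_v$ has no fixed point in $\Omega$. We can therefore put every $c_v$ in the class of $c_*$: take $\Omega$ either free under $\Gamma$, or a union of orbits $\Gamma/\langle c_v\rangle$ in which every $v$ occurs.

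For every $p$, consider the curve over $F^+$ parametrizing isomorphisms $Y\cong V_t$ which respect the form defining $\Gamma_V$. It is geometrically connected and has points at all real places. By (B), after extending $F$ it has a point with $t$ non-integral above $q$. Let $s_0$ be the $p$-adic representation of $G_F$ on this fibre. It satisfies (1), since $\F_p^\Omega$ is free over $\F_p[\Gamma']$, and it satisfies (2). It is irreducible. Indeed, the determinant of a subrepresentation of dimension $k$ would be an algebraic character of weight $k(d-1)$ at good places and of weight $k(k-1)$ at $w$. By (A), we may assume that $s_0$ is automorphic.

\emph{Changing the weight.} Put $F$ in standard position. Then $s_0$ occurs on the group $G$ of (C), at a tame level $U^p$ which is Iwahori at $w$. Choose $\tau$ in inertia at $w$, and $\gamma\in G_F$, such that $h=\tr(\gamma(\tau-1)^{d-1})$ is nonzero on $s_0$. On every space of forms of tame level $U^p$, the Galois trace is a continuous function with values in the Hecke algebra. So $h$ is a limit of integral combinations of Hecke operators away from $p$, and the same combinations serve for all these spaces. We localize all spaces at $\bar s_0$.

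Fix a weight $\lambda$ which gives (3), and suppose that $h$ kills $S_\lambda(U^pU_p,\cO)$ for all $U_p$. Given $k$ and any weight, for small $U_p$ the forms of that weight modulo $p^k$ are a direct sum of copies of $S_0(U^pU_p,\cO/p^k)$, equivariantly for Hecke operators away from $p$. So $h(s_0)\equiv0$ modulo every $p^k$, which is false.

Hence some eigenform of weight $\lambda$ has $h\ne0$. Its semisimple Galois representation $s$ has the same semisimplified reduction as $s_0$, and $s(\tau)$ is a single unipotent Jordan block. So $s$ is irreducible, and therefore automorphic.
\end{proof}

We record a consequence of (2). Let $D_s$ be the normal subgroup of the Zariski closure of $s(G_F)$ generated by the unipotent monodromy at $w$. It is connected and reductive, and it contains an irreducibly acting principal $\SL_2$. So $s$ is irreducible on every open subgroup, and $\tr s$ is nonzero on a dense subset of $G_F$. Principal homomorphisms $\SL_2\to D_s$ are conjugate, so $s(G_F)$ lies in $D_s$ times the scalars. The same remarks apply to the other members of the compatible system of $s$.

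\section{Putting the argument together}\label{sec:final}

\subsection{} We now prove Theorem \ref{main} when $F$ is CM and $r|_{G_{F_\infty}}$ is irreducible. The case $n=1$ is class field theory. So let $n\ge2$, and twist so that the multiplier is $\eps^{1-n}$ on $G_F$.

\emph{Step 1: Auxiliary representations.} Take $r'$ from Proposition \ref{model}. Take $s$ from Proposition \ref{dwork}, with the following choices. The field $L$ splits the reductions of $r$ and $r'$. Both representations are unramified above $q$. The integer $b$ bounds the differences between Hodge--Tate numbers of $r$. Extend $F$ so that the places above $p$ are split over $F^+$ and have even absolute ramification index.

Choose a real quadratic field in which $p$ splits and a large prime $q'$ ramifies. Here $q'$ should be unramified for $F$, $r$, $r'$, $s$ and the field to be avoided. Let $M$ be its compositum with $F$. Choose a CM type of $M$ containing exactly one extension of each embedding of $F$. For $v\mid p$, the two places of $M$ above $v$ then partition the embeddings of $F_v$. We make all these partitions balanced. This is possible because the choice is free at one place of each pair $\{v,v^c\}$.

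Let $\theta$ be a $p$-adic algebraic character of $G_M$ with $\theta\theta^c=\eps^{-1}$, whose Hodge--Tate numbers are $1$ on the CM type and $0$ off it \cite[Lemma A.2.5]{blggt}. For a large integer $k$, put
$$I=\Ind_{G_M}^{G_F}\theta^k,\qquad R_0=r'\otimes I\otimes s,\qquad R_1=r\otimes I\otimes s.$$
These have distinct Hodge--Tate numbers, sign $+1$ and the same multiplier. By Proposition \ref{dwork}(1), they have the same semisimplified reduction. They are linked at all finite places, by Lemma \ref{away} and by Proposition \ref{atp} applied to $r'$ and $r$.

\emph{Step 2: The spanning condition.} Let $\mathbf H$ be the Zariski closure of the image of $G_{F_\infty}$ under $(r,r',I,s)$. It is reductive, so its semisimple elements contain a dense open subset. The monodromy at $w$ shows that $\mathbf H$ contains $1\times1\times1\times D_s$.

The normal subgroup of $G_F$ generated by inertia above $q'$ lies in $G_{F_\infty}$ and acts trivially on $r$, $r'$ and $s$. Its image under $I$ contains an antidiagonal element and, on taking commutators, an infinite diagonal subgroup of $\SL_2$. So $\mathbf H$ contains $1\times1\times D_I\times1$, where $D_I$ is irreducible and contains the diagonal torus of $\SL_2$.

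It follows that $R_1$ is irreducible on $\mathbf H$. Since $r'(\mathbf H^\circ)\supset\SL_n$, the representation $R_0$ has distinct eigenvalues on a dense open subset of $\mathbf H$. Burnside's theorem gives hypothesis (4) of Theorem \ref{transfer} for $i=1$.

For $i=0$, use the open subgroup $\mathbf H^\circ D_I$, on which $R_0$ is irreducible. By Sen's theorem and regularity, a maximal torus of the closure of $r(G_F)$ has distinct weights on $r$. By Lemma \ref{scalar}, the projective image of $G_{F_\infty}$ is open in that of $G_F$, so the same holds for $r(\mathbf H^\circ)$. Hence $R_1$ has distinct eigenvalues on a dense open subset of $\mathbf H^\circ D_I$, and Burnside's theorem applies again.

\emph{Step 3: Automorphy of $r\otimes s$.} The representation $R_0$ is irreducible and lies in a pure regular compatible system of sign $+1$. By (A), it is automorphic after extending $F$. By Theorem \ref{transfer}, so is $R_1=\Ind_{G_M}^{G_F}(r\otimes s\otimes\theta^k)$. An irreducible representation whose induction from a soluble Galois CM extension is automorphic is itself automorphic \cite[Lemma 2.2.4]{blggt}. So after replacing $F$ by $M$, the representation $R=r\otimes s$ is automorphic.

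\emph{Step 4: Cancelling $s$ at another prime.} Write $R_l$ and $s_l$ for the $l$-adic members of the compatible systems of $R$ and $s$. For a set of primes $l$ of positive density, $R_l$ is irreducible \cite[Theorem 1.7]{pt}. After removing a set of density zero, $\bar R_l|_{G_{F(\zeta_l)}}$ is irreducible too \cite[Proposition 5.3.2]{blggt}. Fix a large such $l$, and let $\mathbf G$ be the Zariski closure of the image of $(R_l,s_l)$.

For each $g\in\mathbf G$, the eigenvalues of $R_l(g)$ are the products of those of $s_l(g)$ with some $n$ numbers. Indeed, this condition is Zariski closed and holds at Frobenius elements. Apply it at the generic point of a maximal torus. We find that the formal character of $R_l$ is that of $s_l$ times a sum of $n$ characters $\alpha_1,\dots,\alpha_n$. The character ring is a domain, so this sum is unique. It is therefore invariant under the normalizer of the torus.

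The monodromy at $w$ gives a homomorphism $\SL_2\to\mathbf G$, by the Jacobson--Morozov theorem. By (A), $s_l$ is irreducible on this $\SL_2$, and $R_l$ restricts to $n$ copies of it. Choose the maximal torus to contain the diagonal torus of $\SL_2$. The $\alpha_i$ are then trivial on this diagonal torus, and so on its conjugates under the normalizer. These conjugates generate a maximal torus of the normal subgroup $\mathbf G_1$ generated by the $\SL_2$. Hence $R_l|_{\mathbf G_1}\cong s_l^{\oplus n}$, and
$$R_l\cong r_l\otimes s_l,\qquad r_l=\Hom_{\mathbf G_1}(s_l,R_l).$$

\emph{Step 5: Conclusion.} The representation $r_l$ is contained in $R_l\otimes s_l^\vee$. So it is finitely ramified, and crystalline with Hodge--Tate numbers bounded independently of $l$. As $l$ is large, it is potentially diagonalizable \cite[Lemma 1.4.3]{blggt}. Its Hodge--Tate numbers are distinct and $\bar r_l|_{G_{F(\zeta_l)}}$ is irreducible, since the same is true of $R_l$. Cancelling $\tr s_l$, which is nonzero on a dense set, shows that $r_l$ is polarizable. Signs are multiplicative, so its sign is $+1$.

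By \cite[Theorem 4.5.1]{blggt}, $r_l$ is automorphic after extending $F$. Let $r_p$ be the $p$-adic member of its compatible system. Then $r_p\otimes s$ and $r\otimes s$ have the same traces at almost all Frobenius elements, and hence everywhere. Cancelling $\tr s$ gives $r\cong r_p$. So $r$ is automorphic. \qed

\section{An induction argument}\label{sec:ind}

\subsection{} Whenever the conclusion of Theorem \ref{main} holds for an irreducible $r$, Corollary \ref{cor} follows by Brauer induction. This is the argument of \cite[Theorem 5.5.1 and Corollary 5.4.3]{blggt}, which needs only potential automorphy with control of linear disjointness. The members of the resulting system are polarizable, as one sees from traces. They have sign $+1$. Indeed, if $F'$ is disjoint from the field cut out by the component group of the system, then restriction to $G_{F'}$ changes none of the Zariski closures, and the sign can be tested over $F'$.

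\begin{proof}[End of the proof of Theorem \ref{main} and Corollary \ref{cor}]
Let $F$ be CM and let $r$ satisfy the general form of (4). As a $G_F$-module, $\mathrm{End}_{G_{F_\infty}}(r)$ is a sum of characters $\chi$ with $r\cong r\otimes\chi$. These satisfy $\chi^n=1$. So this algebra is the endomorphism algebra over a finite extension of $F$, and it is commutative by regularity. The constituents of $r|_{G_{F_\infty}}$ are therefore pairwise non-isomorphic.

If $V$ is one of them, then $r=\Ind_{G_{F_1}}^{G_F}V$ for a CM field $F_1\subset F_\infty$. By (4), the symmetric pairing on $r$ is nondegenerate on $V$. So \S\ref{sec:final} applies to $V$ over $F_1$, and $V$ lies in a pure compatible system of sign $+1$. The induced system contains $r$, so it is regular. Now (A) gives the theorem for $r$.

If $F$ is totally real, apply the CM case over $FK$, with $F_0K$ in place of $F_0$. Here $K$ is an imaginary quadratic field ramified at a large prime at which all the data are unramified. Then descend to the maximal totally real subfield by \cite[Lemma 2.2.2]{blggt}.
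\end{proof}

\begin{proof}[Proof of Corollary \ref{odd}]
As above, we may take $F$ to be CM. By Schur's lemma, the pairing on $r$ is symmetric or alternating. So it is symmetric if $n$ is odd.

The group $\Gal(F_\infty/F)$ permutes the constituents of $r|_{G_{F_\infty}}$ transitively. Their number divides $n$, and it is a power of $p$ if $p$ is odd and $\zeta_p\in F$. In both cases of the corollary it is odd. So the involution $V\mapsto(V^c)^\vee\otimes\mu$ fixes some constituent. It commutes with the action of $\Gal(F_\infty/F)$, so it fixes all of them. This is (4).
\end{proof}

\end{document}
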